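\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\numberwithin{equation}{section}

\title{The standard conjectures for threefolds of intermediate Kodaira dimension}
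\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Grothendieck's standard conjectures for all smooth projective threefolds of Kodaira dimension one or two over fields of positive characteristic. More generally, we prove them for every threefold which is swept out by surfaces not of general type. There is no restriction on the characteristic, on the singular fibers, or on liftability. Over the complex numbers the result is due to Tankeev. In place of Hodge theory we use Newton slopes, to show that a one-parameter family of K3 or abelian surfaces with a transcendental monodromy-invariant class of degree two is isotrivial up to isogeny.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper establishes the standard conjectures \cite{Gro69} for threefolds of intermediate Kodaira dimension. Let $k$ be a field of characteristic $p>0$, and let $\ell\neq p$ be a prime.

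\begin{thm}\label{thmMain}
Let $X$ be a smooth projective geometrically connected threefold over $k$ of Kodaira dimension $1$ or $2$. Then the standard conjecture of Lefschetz type holds for $X$. In particular, for every ample class $h$, the inverse of
\[
h\colon H^2(X_{\ol k},\Q_\ell(1))\longrightarrow H^4(X_{\ol k},\Q_\ell(2))
\]
is induced by an element of $\CH^2(X\times X)_\Q$.
\end{thm}

For a threefold, the standard conjecture of Hodge type amounts to the Hodge index theorem. The remaining conjectures therefore follow.

\begin{cor}\label{corIntro}
All of the standard conjectures hold for $X$ as in Theorem \ref{thmMain}. Thus the K\"unneth components of the diagonal of $X$ are algebraic, and $\ell$-adic homological equivalence agrees with numerical equivalence on $X$.
\end{cor}

We deduce Theorem \ref{thmMain} from a statement about covering families. Suppose that $k$ is algebraically closed, and let $\Omega$ be an algebraic closure of $k(t)$. A smooth projective connected surface $F$ over $\Omega$ is said to \textbf{sweep out} a threefold $X$ over $k$ if there is a $k$-embedding of function fields $k(X)\hookrightarrow\Omega(F)$. Equivalently, $X$ is dominated by a one-parameter family of surfaces with geometric generic fiber $F$. The dominant map is allowed to be inseparable.

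\begin{thm}\label{thmSwept}
Let $X$ be a smooth projective connected threefold over an algebraically closed field of characteristic $p$. If $X$ is swept out by a surface which is not of general type, then the standard conjecture of Lefschetz type holds for $X$.
\end{thm}

\begin{rem}
Theorem \ref{thmSwept} applies to uniruled threefolds, and to Calabi--Yau threefolds fibered in curves of genus one, K3 surfaces or abelian surfaces. We do not prove the standard conjectures for arbitrary threefolds of Kodaira dimension $0$ or $3$. For $p>5$ these are the only cases left in dimension three (Corollary \ref{corNegative}).
\end{rem}

\subsection*{Prior work on the standard conjectures}

The conjecture of Lefschetz type is classical for curves, surfaces and abelian varieties, and it is inherited by products and hyperplane sections \cite{Kle68}. The first open dimension is three. Tankeev \cite{Tan11} proved the conjecture for complex threefolds of Kodaira dimension less than three. That is the closest earlier result, and we follow it in studying a threefold through its Iitaka fibration. Arapura \cite{Ara06} and Charles \cite{Cha13} gave criteria for the conjecture over $\mathbb{C}$ which play the role of our Section \ref{secDominant}. These works rely on polarized Hodge structures.

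In positive characteristic, recent progress has concerned abelian varieties. OpenAI's proof of the Hodge conjecture for CM abelian varieties \cite{OAI26}, together with theorems of Milne, gives the conjecture of Hodge type for all of them; see \cite{Mil26}. We do not use these results. Tankeev's theorem also passes by specialization to reductions of the threefolds it covers. We know of no earlier treatment of general elliptic, K3-fibered or abelian-fibered threefolds in characteristic $p$. Our main arithmetic inputs are the Tate conjecture for homomorphisms of abelian varieties \cite{Zar75,MB85} and for K3 surfaces \cite{MP15,KMP16,IIK21}.

\subsection*{Sketch of the proof of Theorem \ref{thmSwept}}

We first show that the conjecture descends along dominant rational maps of threefolds (Proposition \ref{propDescent}). Over $\mathbb{C}$ this follows from the Hodge--Riemann relations; here we use the decomposition theorem. We may thus assume that $X$ is fibered over a curve with geometric generic fiber $F$. The contribution of $H^1(F)$ to $H^2(X)$ is controlled by a divisor on $F\times F$. What remains is the part of $H^2(F)$ fixed by monodromy, and the conjecture holds if this fixed part is spanned by divisors (Proposition \ref{propPencil}).

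A fixed class need not be a Tate class, since it is only invariant under \emph{geometric} monodromy. For an elliptic threefold we deal with this by fibering over the $j$-line. The fiber $F$ becomes the product of a curve with a nonconstant elliptic curve, and a place of multiplicative reduction forces the fixed classes to be Tate classes (Proposition \ref{propElliptic}).

When $F$ is a K3 or abelian surface, transcendental fixed classes can occur. Since $h^{0,2}=1$, comparing the Newton and Hodge polygons shows that the part of crystalline cohomology of slope less than one is simple or zero. We deduce that a single transcendental fixed class makes all of $H^2(F)$ fixed (Proposition \ref{propDichotomy}). For K3 surfaces, a rigidity property of lattices in a simple isocrystal then shows that the Hodge filtration is horizontal, so that $F$ is constant (Proposition \ref{propConstant}). In this case $X$ is dominated by the product of a curve and a surface.

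\subsection*{Structure of the paper}

Section \ref{secNotation} contains notation and the results we quote. Section \ref{secDominant} treats dominant rational maps, and Section \ref{secPencil} reduces the problem to fixed parts. These are computed for elliptic threefolds in Section \ref{secElliptic}, and for K3 and abelian surfaces in Sections \ref{secFixed} and \ref{secIsotrivial}. The two theorems are proved in Section \ref{secProof}, and their consequences in Section \ref{secConsequences}. Appendix \ref{appCris} records the facts about crystalline cohomology that we need.

\section{Notation and conventions}\label{secNotation}

Unless otherwise stated, $k$ is algebraically closed of characteristic $p$, and varieties are integral. We write $\Omega$ for an algebraic closure of $k(t)$. For a finite extension $K/k(t)$ inside $\Omega$, we put $G_K=\Aut(\Omega/K)$. Frobenius elements are geometric.

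\subsection{Cohomology and divisors}

We write $H^i(X)$ for $\ell$-adic cohomology with coefficients in $\Q_\ell$. Over an algebraically closed field we fix an isomorphism $\Z_\ell\cong\Z_\ell(1)$ and omit Tate twists.

Let $X$ be smooth and projective of dimension $d\geq2$, with ample class $h$. We let $N(X)\subseteq H^2(X)$ denote the $\Q_\ell$-span of the divisor classes, so that $N(X)\cong\NS(X)\otimes\Q_\ell$. The form $(a,b)\mapsto a\cdot b\cdot h^{d-2}$ is nondegenerate on $H^2(X)$ by the hard Lefschetz theorem \cite{Del80}, and on $N(X)$ by the Hodge index theorem. If $U\subseteq X$ is a dense open subset, then by purity the kernel of $H^2(X)\to H^2(U)$ is spanned by the divisorial components of $X\setminus U$.

\subsection{The conjecture of Lefschetz type}

Conjecture $B(X)$ asserts that for each $i\leq d$, the inverse of $h^{d-i}\colon H^i(X)\to H^{2d-i}(X)$ is induced by a cycle on $X\times X$ with rational coefficients.

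\begin{thm}[{\cite[\S2 and its appendix]{Kle68}, \cite[\S4]{Kle94}}]\label{thmKleiman}
Let $X$ be smooth and projective of dimension $d$.
\begin{enumerate}[(i)]
\item $B(X)$ holds if and only if, for each $i\leq d$, some cycle on $X\times X$ with rational coefficients induces an isomorphism $H^{2d-i}(X)\to H^i(X)$. In particular $B(X)$ is independent of $h$.
\item The inverse of $h^{d-1}\colon H^1(X)\to H^{2d-1}(X)$ is induced by a $\Q$-divisor on $X\times X$.
\item Conjecture $B$ holds for curves, surfaces and abelian varieties. It is stable under products and smooth hyperplane sections, and it implies that the K\"unneth projectors are algebraic.
\end{enumerate}
\end{thm}

\subsection{Resolution of singularities}

Every projective threefold over $k$ has a projective resolution which is an isomorphism over the regular locus \cite{CP08}. We use this without further comment, also to resolve rational maps between threefolds.

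\subsection{The Tate conjecture for divisors}

\begin{thm}\label{thmTate}
Let $K_0$ be a finitely generated field of characteristic $p$, with absolute Galois group $\Gamma$.
\begin{enumerate}[(i)]
\item For abelian varieties $A,A'$ over $K_0$, we have $\Hom(A,A')\otimes\Q_\ell=\Hom_\Gamma(V_\ell A,V_\ell A')$.
\item For a K3 or abelian surface $F$ over $K_0$, the space $H^2(F_{\ol{K}_0},\Q_\ell(1))^\Gamma$ is spanned by divisor classes.
\end{enumerate}
\end{thm}

Part (i), which implies (ii) for abelian surfaces, is due to Tate, Zarhin and Mori; see \cite{Zar75} and \cite[Chapitre XII]{MB85}. For K3 surfaces see \cite{MP15} when $p$ is odd, and \cite{KMP16,IIK21} when $p=2$.

\section{Dominant rational maps}\label{secDominant}

In this section we show that conjecture $B$ descends along dominant rational maps of threefolds. We begin by reformulating it modulo divisors.

\begin{lem}\label{lemCriterion}
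Let $X$ be a smooth projective threefold. Then $B(X)$ holds if and only if there is $\theta\in\CH^2(X\times X)\otimes\Q_\ell$ such that
\begin{equation}\label{eqCriterion}
\theta_*H^4(X)+N(X)=H^2(X).
\end{equation}
\end{lem}

\begin{proof}
Necessity is clear. Suppose that $\theta$ satisfies \eqref{eqCriterion}, and let $h$ be ample. The endomorphism $a\mapsto\theta_*(ha)$ of $H^2(X)$ is algebraic, so it preserves $N(X)$. By hard Lefschetz and \eqref{eqCriterion}, it is surjective on $H^2(X)/N(X)$, and hence bijective there.

Let $(D_i)$ and $(D_i^*)$ be dual bases of $\NS(X)_\Q$ for the form $a\cdot b\cdot h$, and put $\delta=\sum_iD_i\times D_i^*$. Then $a\mapsto\delta_*(ha)$ is a projection onto $N(X)$. It follows that $a\mapsto(\theta+c\delta)_*(ha)$ is bijective for all but finitely many $c\in\Q_\ell$. So some $\Q_\ell$-linear combination of cycles induces an isomorphism $H^4(X)\to H^2(X)$. The determinant is a polynomial in the coefficients of the combination, so some rational combination does as well.

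This verifies the condition of Theorem \ref{thmKleiman}(i) for $i=2$. For $i=0$ and $i=3$ use the fundamental class of $X\times X$ and the diagonal. For $i=1$ use Theorem \ref{thmKleiman}(ii).
\end{proof}

\begin{lem}\label{lemKernel}
Let $f\colon Y\to X$ be a surjective morphism of smooth projective threefolds, and let $h$ be ample on $X$. Then the kernel of $f^*h\colon H^2(Y)\to H^4(Y)$ lies in the span of the prime divisors which $f$ contracts to points.
\end{lem}

\begin{proof}
Spread out $f$, $h$ and the finitely many contracted divisors over an integral scheme of finite type over $\F_p$. After shrinking it, these divisors have geometrically integral fibers, and no other divisor in a geometric fiber is contracted to a point. By smooth and proper base change, we may therefore assume that $k=\ol\F_p$. We may also extend the coefficients to $\ol\Q_\ell$.

The set $Z\subset X$ of points with two-dimensional fiber is finite, and the locus of one-dimensional fibers has dimension at most one. Hence $f$ is semismall over $X\setminus Z$. By the decomposition theorem \cite[5.4.5]{BBD82},
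\[
Rf_*\ol\Q_\ell[3]\cong\bigoplus_iP^i[-i],
\]
where the $P^i$ are pure perverse sheaves, supported on $Z$ for $i\neq0$. Thus
\[
H^2(Y)=H^{-1}(X,P^0)\oplus H^0(X,P^{-1}).
\]
Cup product with $h$ respects the decomposition of the complex. It is injective on $H^{-1}(X,P^0)$, by hard Lefschetz for pure perverse sheaves \cite[5.4.10]{BBD82}. Its kernel on $H^2(Y)$ therefore lies in $H^0(X,P^{-1})$. Classes in this summand vanish on $Y\setminus f^{-1}(Z)$, so they are combinations of divisors contained in $f^{-1}(Z)$.
\end{proof}

\begin{prop}\label{propDescent}
Let $Y\dashrightarrow X$ be a dominant rational map of smooth projective threefolds. Then $B(Y)$ implies $B(X)$.
\end{prop}

\begin{proof}
Let $g\colon Y'\to Y$ be a birational morphism with $Y'$ smooth and projective. For $a\in H^2(Y')$, the class $a-g^*g_*a$ vanishes on a dense open subset. Hence
\begin{equation}\label{eqBirational}
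H^2(Y')=g^*H^2(Y)+N(Y').
\end{equation}
Moreover $g_*$ is surjective. So if $\theta$ satisfies \eqref{eqCriterion} on $Y$, then $g^*\theta_*g_*$ satisfies it on $Y'$. We may thus assume that the given map is a morphism $f\colon Y\to X$.

Choose ample classes $h$ on $X$ and $h'$ on $Y$. Let $\Lambda\colon H^4(Y)\to H^2(Y)$ be the inverse of cup product with $h'$, which is algebraic by hypothesis. Define an endomorphism of $H^2(Y)$ by
\[
u(a)=\Lambda(f^*h\cdot a).
\]
It is algebraic, so it preserves $N(Y)$. It is self-adjoint for the form $a\cdot b\cdot h'$, because $u(a)\cdot b\cdot h'=a\cdot b\cdot f^*h$. Hence it preserves the orthogonal complement of $N(Y)$, and by Lemma \ref{lemKernel} it is injective on this complement. So $u$ is invertible on $H^2(Y)/N(Y)$, and its inverse there is $P(u)$ for some $P\in\Q_\ell[x]$. For $a\in H^2(X)$ we obtain
\[
f_*P(u)\Lambda f^*(ha)=f_*P(u)u(f^*a)\equiv f_*f^*a=(\deg f)\,a\pmod{N(X)}.
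\]
The correspondence $f_*P(u)\Lambda f^*$ therefore satisfies \eqref{eqCriterion}.
\end{proof}

\section{Reduction to fixed parts}\label{secPencil}

We now isolate the classes which obstruct conjecture $B$ for a threefold fibered over a curve.

\begin{defn}
Let $F$ be a smooth projective surface over $\Omega$, with a model $F_K$ over a finite extension $K/k(t)$. The \textbf{fixed part} $\Fix(F)\subseteq H^2(F)$ is the space of classes fixed by an open subgroup of $G_K$.
\end{defn}

The fixed part does not depend on the model, and it contains $N(F)$. When $K$ is large enough it equals $H^2(F)^{G_K}$.

\begin{prop}\label{propPencil}
Let $X$ be a smooth projective threefold swept out by a surface $F$. If $\Fix(F)=N(F)$, then $B(X)$ holds.
\end{prop}

\begin{proof}
Fix an ample class $h$ on $F$. By Theorem \ref{thmKleiman}(ii), some $\Q$-divisor $\lambda$ on $F\times F$ induces the inverse of $h\colon H^1(F)\to H^3(F)$. Choose $K=k(C)$, with $C$ a smooth projective curve, over which $F$, $h$, $\lambda$ and generators of $\NS(F)$ are defined, and such that $k(X)\subseteq K(F_K)$. Let $f\colon Y\to C$ be a morphism from a smooth projective threefold with generic fiber $F_K$. By Proposition \ref{propDescent}, it is enough to prove $B(Y)$.

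Let $U\subseteq C$ be a dense affine open subset over which $f$ is smooth, and put $Y_U=f^{-1}(U)$. Since $U$ has cohomological dimension one, the Leray spectral sequence gives an exact sequence
\begin{equation}\label{eqLeray}
0\to H^1(U,R^1f_*\Q_\ell)\to H^2(Y_U)\to H^2(F)^{G_K}\to0.
\end{equation}
Extend $h$ to a divisor class on $Y$, and $\lambda$ to a $\Q$-divisor on $Y_U\times_UY_U$. Let $\theta$ be the closure of $\lambda$ in $Y\times Y$, a cycle of codimension two. The projection formula gives
\[
(\theta_*b)|_{Y_U}=\lambda_*(b|_{Y_U})\qquad(b\in H^4(Y)).
\]
The relative correspondence $\lambda_*\circ h$ is an endomorphism of the complex $Rf_*\Q_\ell$ on $U$, so it acts on \eqref{eqLeray}. It is the identity on $R^1f_*\Q_\ell$, and hence on the first term.

Let $a\in H^2(Y)$. Its restriction to $F$ lies in $\Fix(F)=N(F)$. After subtracting an element of $N(Y)$, we may assume that this restriction is zero. Then $a|_{Y_U}$ lies in the first term of \eqref{eqLeray}. Therefore $\theta_*(ha)-a$ vanishes on $Y_U$, and so belongs to $N(Y)$. Lemma \ref{lemCriterion} now gives $B(Y)$.
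\end{proof}

\section{Elliptic threefolds}\label{secElliptic}

In this section we treat threefolds covered by curves of genus at most one. We need a form of Theorem \ref{thmTate}(i) for geometric monodromy. See \cite{Zar13} for related results over function fields with constant field $\ol\F_p$.

\begin{prop}\label{propElliptic}
Let $E$ be an elliptic curve over $\Omega$ with $j(E)\notin k$, and let $D$ be a smooth projective curve over $\Omega$. Then $\Fix(D\times E)=N(D\times E)$.
\end{prop}

\begin{proof}
Let $J$ be the Jacobian of $D$. By the K\"unneth formula, we must show that for all sufficiently large $K=k(C)$, the space
\[
W=\Hom_{G_K}(V_\ell E,V_\ell J)
\]
is spanned by homomorphisms $E\to J$. Let $c\in C$ be a pole of $j(E)$. For $K$ large, $E$ and $J$ have semistable reduction at $c$, and the reduction of $E$ is multiplicative.

Descend $C$, $c$, $E$, $J$ and their semiabelian models at $c$ to a finitely generated subfield $k_0\subseteq k$, over which the tori in the two special fibers are split. Let $K_0$ be the function field of the descended curve, let $\Gamma$ be its absolute Galois group, and let $\Gamma^g$ be the kernel of $\Gamma\to\Gal(k_0^{\mathrm{sep}}/k_0)$. Then $G_K$ has image $\Gamma^g$ in $\Gamma$, so $\Gamma/\Gamma^g$ acts on $W$. Let $I\subseteq\Gamma_c\subseteq\Gamma$ be inertia and decomposition groups at $c$. We have $I\subseteq\Gamma^g$. Since $c$ is $k_0$-rational, $\Gamma_c$ surjects onto $\Gamma/\Gamma^g$.

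Write $V^tE\subseteq V_\ell E$ and $V^tJ\subseteq V_\ell J$ for the toric parts. The group $\Gamma_c$ acts on both through the cyclotomic character. For $\sigma\in I$, we have $(\sigma-1)V_\ell J\subseteq V^tJ$, and the subspaces $(\sigma-1)V_\ell E$ span the line $V^tE$ \cite[Expos\'e IX]{SGA7}. Restriction thus defines a $\Gamma_c$-equivariant map
\[
W\longrightarrow\Hom(V^tE,V^tJ),
\]
and $\Gamma_c$ acts trivially on the target. The representation $V_\ell E$ of $\Gamma^g$ is irreducible, because $j(E)$ is nonconstant \cite{Igu59}. So every nonzero element of $W$ is injective, and the displayed map is injective too.

It follows that $\Gamma_c$, and hence $\Gamma$, acts trivially on $W$. We conclude by Theorem \ref{thmTate}(i).
\end{proof}

\begin{cor}\label{corCurves}
Let $\Omega'$ be an algebraically closed extension of $k$ of transcendence degree two, and let $G$ be a smooth projective curve of genus at most one over $\Omega'$. If $X$ is a smooth projective threefold with a $k$-embedding $k(X)\hookrightarrow\Omega'(G)$, then $B(X)$ holds.
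\end{cor}

\begin{proof}
Suppose that $G$ has genus zero, or that $j(G)\in k$. Then $G$ is the base change of a curve $G_0$ over $k$. As $k(X)$ is finitely generated, $X$ is dominated by $S\times G_0$ for some smooth projective surface $S$. Apply Theorem \ref{thmKleiman}(iii) and Proposition \ref{propDescent}.

Otherwise, identify $\Omega$ with the algebraic closure of $k(j(G))$ in $\Omega'$. Then $G$ is the base change of an elliptic curve $E$ over $\Omega$ with $j(E)\notin k$. The extension $\Omega'/\Omega$ has transcendence degree one, so $k(X)$ embeds in $\Omega(D\times E)$ for some smooth projective curve $D$ over $\Omega$. Apply Propositions \ref{propElliptic} and \ref{propPencil}.
\end{proof}

\section{Fixed parts of K3 and abelian surfaces}\label{secFixed}

The goal of this section is Proposition \ref{propDichotomy}, according to which the fixed part of a K3 or abelian surface is either algebraic or as large as possible. The following lemma is known for K3 surfaces \cite{YY08,Tae16}, and the same argument applies to abelian surfaces.

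\begin{lem}\label{lemConjugate}
Let $S$ be a K3 or abelian surface over $\F_q$. The eigenvalues of Frobenius on $H^2(S_{\ol\F_q},\Q_\ell(1))$ which are not roots of unity are all conjugate over $\Q$. If there is such an eigenvalue, then $S$ is not supersingular.
\end{lem}

\begin{proof}
By \cite{KM74}, the characteristic polynomial of Frobenius has rational coefficients and can be computed in crystalline cohomology. Let $M$ be the part of slope less than one of the isocrystal $H^2_{\mathrm{cris}}(S/W(\F_q))[1/p]$. Every simple subquotient of $M$ contributes a positive integer to $\sum(1-\lambda)$, the sum being over the slopes $\lambda$ of $M$ with multiplicity. This sum is at most one, by \ref{factMazur}. So $M$ is simple or zero.

If $M\neq0$, then the $q$-power Frobenius generates a field over $\Q_p$ inside the division algebra of endomorphisms of $M$. Hence the eigenvalues on $H^2(1)$ which have negative valuation in $\ol\Q_p$ are all conjugate over $\Q_p$.

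Let $\beta$ be an eigenvalue which is not a root of unity. Its complex conjugates have absolute value one, so by Kronecker's theorem it is not an algebraic integer. Since $q\beta$ is an algebraic integer, some conjugate of $\beta$ in $\ol\Q_p$ has negative valuation. Both assertions follow.
\end{proof}

\begin{nota}\label{notSpread}
Let $F$ be a K3 or abelian surface over $\Omega$. Choose a model $F_K$ such that $\Fix(F)=H^2(F)^{G_K}$ and $G_K$ acts trivially on $H^2(F,\Z/\ell^2)$. Spread it out to a diagram
\[
\mc F\xrightarrow{\ f\ }\mc U\xrightarrow{\ g\ }T.
\]
Here $T$ is a smooth integral $\F_p$-scheme of finite type with function field $k_0\subseteq k$, the morphism $g$ is smooth with geometrically connected fibers of dimension one, and $f$ is a smooth projective family of K3 or abelian surfaces. Put $V=R^2f_*\Q_\ell(1)$. After enlarging $k_0$ and shrinking $T$, we may assume that
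\begin{enumerate}[(i)]
\item $g$ has a section $s$;
\item $R^2f_*(\Z/\ell^2)(1)$ is constant;
\item $R^2g_!V$ is lisse.
\end{enumerate}
By (ii), the eigenvalues of elements of $\pi_1(\mc U)$ on $V$ are congruent to $1$ modulo $\ell^2$. Such an eigenvalue is a root of unity only if it equals $1$.

The space $\Fix(F)$ consists of the invariants of the normal subgroup $\pi_1(\mc U_{\ol k_0})$ of $\pi_1(\mc U_{k_0})$. Since $\mc U$ is normal, $\pi_1(\mc U_{k_0})\to\pi_1(\mc U)$ is surjective. So $\Fix(F)$ defines a lisse subsheaf $V_0\subseteq V$. Put $W=s^*V_0$. We have $V_0\cong g^*W$ on $\mc U_{k_0}$, and hence on $\mc U$ by the same surjectivity.
\end{nota}

\begin{prop}\label{propDichotomy}
Let $F$ be a K3 or abelian surface over $\Omega$ with $\Fix(F)\neq N(F)$. Then $\Fix(F)=H^2(F)$, and $F$ is not supersingular.
\end{prop}

\begin{proof}
We use Notation \ref{notSpread}. We first claim that for some closed point $\tau\in T$, the element $\Frob_\tau$ has an eigenvalue on $W$ which is not a root of unity.

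Suppose not. Then every $\Frob_\tau$ is unipotent on $W$. Apply Theorem \ref{thmTate}(ii) to the fiber $\mc F_{s(\tau)}$. The Frobenius invariants in its $H^2(1)$ are spanned by divisors, so they are nondegenerate for the cup product. Their orthogonal complement then has no eigenvalue $1$, which means that $\Frob_{s(\tau)}$ acts trivially on its generalized $1$-eigenspace. Thus every $\Frob_\tau$ acts trivially on $W$, and $W$ is constant by the Chebotarev density theorem. So $\Fix(F)$ is invariant under $\pi_1(\mc U)$. Theorem \ref{thmTate}(ii), applied over the function field of $\mc U$, gives $\Fix(F)=N(F)$. This contradiction proves the claim.

Fix $\tau$ as in the claim, and an eigenvalue $\beta$ on $W$ which is not a root of unity. By Lemma \ref{lemConjugate}, the fiber $\mc F_{s(\tau)}$ is not supersingular. Hence $F$ is not supersingular, by \ref{factKatz}.

Let $\Sigma\subset\ol\Q_\ell$ be the set of conjugates of $\beta$ over $\Q$. These are eigenvalues of $\Frob_{s(\tau)}$ on $V$, so they are $\ell$-adic units. Let $\deg\colon\pi_1(\mc U_\tau)\to\widehat\Z$ be the degree map relative to the residue field of $\tau$. For $\gamma\in\pi_1(\mc U_\tau)$, consider the operator
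\[
R(\gamma)=(\gamma-1)\prod_{b\in\Sigma}\bigl(\gamma-b^{\deg\gamma}\bigr)
\]
on a stalk of $V\otimes\ol\Q_\ell$. It depends continuously on $\gamma$.

If $x\in\mc U_\tau$ is a closed point of degree $n$, then $\beta^n$ is an eigenvalue of $\Frob_x$ on $V_0=g^*W$. By Lemma \ref{lemConjugate}, every eigenvalue of $\Frob_x$ on $V$ is either $1$ or of the form $b^n$ with $b\in\Sigma$. Hence $R(\Frob_x)$ is nilpotent. Frobenius elements are dense in $\pi_1(\mc U_\tau)$, so $R(\gamma)$ is nilpotent for all $\gamma$.

Taking $\deg\gamma=0$, we find that the geometric fundamental group $\pi_1(\mc U_{\ol\tau})$ acts on $V$ by unipotent operators. This action is semisimple \cite[Corollaire 3.4.13]{Del80}, and therefore trivial. Up to a twist, the stalk of $R^2g_!V$ at a geometric point of $T$ is the space of coinvariants of the fundamental group of the fiber. Since $R^2g_!V$ is lisse, $\pi_1(\mc U_{\ol k_0})$ also acts trivially on $V$. That is, $\Fix(F)=H^2(F)$.
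\end{proof}

\section{Isotriviality}\label{secIsotrivial}

We now show that the surfaces in Proposition \ref{propDichotomy} come from $k$, up to isogeny in the abelian case. Polarized families of K3 surfaces of constant finite height over a \emph{complete} curve are known to be isotrivial \cite{GK00}. Our base is affine, and we use the triviality of the monodromy instead.

For the next two lemmas, let $Z$ be a smooth affine geometrically connected curve over $\F_q$, and let $f\colon\mc F\to Z$ be a smooth projective family of K3 surfaces. Assume that $R^2f_*\Q_\ell$ is constant on $Z_{\ol\F_q}$. Let $\mc A$ and $(H,\nabla,\varphi)$ be as in \ref{factFamily}, and let
\[
M=H[1/p]^{\nabla=0}.
\]
Then $(M,\varphi)$ is an isocrystal over $\F_q$.

\begin{lem}\label{lemConstantCrystal}
The natural map $M\otimes_{W(\F_q)}\mc A\to H[1/p]$ is an isomorphism.
\end{lem}

\begin{proof}
The group $H^2_c(Z_{\ol\F_q},R^2f_*\Q_\ell)$ has dimension $22$ and is pure of weight $4$. The group $H^1_c$ has weights at most $3$ \cite[Th\'eor\`eme 3.3.1]{Del80}, and $H^0_c=0$. So the $L$-function of $R^2f_*\Q_\ell$, written in lowest terms, has a denominator of degree $22$.

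Let $\mc H^\dagger$ be the overconvergent $F$-isocrystal of \ref{factRigid}. It has the same $L$-function, so the trace formula gives $\dim H^2_c(Z,\mc H^\dagger)\geq22$. The underlying isocrystal is self-dual and has rank $22$. By Poincar\'e duality it has $22$ linearly independent horizontal sections, and is therefore trivial. The same then holds for the module with connection $H[1/p]$.
\end{proof}

\begin{lem}\label{lemHorizontal}
Suppose that the generic fiber of $f$ is not supersingular. Then the Kodaira--Spencer map of $f$ is zero.
\end{lem}

\begin{proof}
Let $L$ be an algebraic closure of $\F_q(Z)$, and put $H_L=H\otimes_{\mc A}W(L)$. By \ref{factKatz}, the part $H_+$ of $H_L$ of slope greater than one is a direct summand with Hodge slopes $1,\dots,1,2$. The semilinear operator $\Pi=\varphi/p$ is thus topologically nilpotent on $H_+$, and $H_+/\Pi H_+$ has length one.

We claim that every $\Pi$-stable lattice $\Lambda'\subset H_+[1/p]$ has the form $\Pi^nH_+$. After applying a power of $\Pi$, we may assume that $\Lambda'\subseteq H_+$ and that $\Lambda'$ contains an element $x\notin\Pi H_+$. Then $\Pi^ix$ generates $\Pi^iH_+/\Pi^{i+1}H_+$ for every $i\geq0$. So $\Lambda'+\Pi^mH_+=H_+$ for all $m$, and $\Lambda'=H_+$. This proves the claim.

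Let $M_+\subseteq M$ be the part of slope greater than one. By Lemma \ref{lemConstantCrystal}, we have $M_+\otimes W(L)=H_+[1/p]$. Since $\Pi$ has positive slope on $M_+$, there is a $\Pi$-stable $W(\F_q)$-lattice $\Lambda\subset M_+$. By the claim, after replacing $\Lambda$ with its image under a power of $\Pi$, we have
\[
\Lambda\otimes_{W(\F_q)}W(L)=H_+.
\]
In particular $(\Lambda,\varphi)$ has Hodge slopes $1,\dots,1,2$. So there is $v\in\Lambda\setminus p\Lambda$ with $\varphi(v)\in p^2\Lambda$.

The map $\mc A/p\to L$ is injective and $H$ is projective, so $H[1/p]\cap H_L=H$. Thus $v$ is a horizontal element of $H$. Its reduction $\ol v\in H^2_{\mathrm{dR}}(\mc F/Z)$ is horizontal, and it is nonzero at the generic point because $H_+$ is a direct summand of $H_L$. Since $\varphi(v)\in p^2H_L$, the class $\ol v$ lies in $\Fil^2$ by \ref{factMazur}. The line bundle $\Fil^2$ is therefore stable under $\nabla$, and we conclude by \ref{factKS}.
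\end{proof}

\begin{prop}\label{propConstant}
Let $F$ be a K3 or abelian surface over $\Omega$ with $\Fix(F)\neq N(F)$.
\begin{enumerate}[(i)]
\item If $F$ is abelian, then it is isogenous to the base change of an abelian surface over $k$.
\item If $F$ is a K3 surface, then it is isomorphic to the base change of a K3 surface over $k$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{propDichotomy}, we have $\Fix(F)=H^2(F)$, and $F$ is not supersingular.

(i) An automorphism of $H^1(F)$ which acts trivially on $\bigwedge^2H^1(F)$ is $\pm1$. So for large $K$ we have $F[\ell^\infty]\subseteq F_K(K)$. Let $A_K\to F_K$ be the $K/k$-trace, where $A$ is an abelian variety over $k$. This map has finite kernel, and the cokernel of $A(k)\to F_K(K)$ is finitely generated by the Lang--N\'eron theorem \cite{Con06}. The divisible group $F[\ell^\infty]$ maps to zero in this cokernel. It is Zariski dense, so $A_K\to F_K$ is an isogeny.

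(ii) Choose a primitive polarization of $F$. The stack of primitively polarized K3 surfaces of the same degree is a Deligne--Mumford stack of finite type over $\F_p$ \cite{Riz06}. Let $\mc M$ be a scheme of finite type which is an \'etale cover of it. Then $F$ is given by a point of $\mc M(\Omega)$. Suppose for a contradiction that this point does not lie in $\mc M(k)$.

In Notation \ref{notSpread}, we may arrange that $\mc F$ is the pullback of the universal family along a morphism $\mu\colon\mc U\to\mc M$. By our supposition, $(\mu,g)\colon\mc U\to\mc M\times T$ is quasi-finite on a dense open subset. Choose a closed point $x$ of this subset such that $\mc F_x$ is not supersingular, and put $\tau=g(x)$. Then $\mu$ is nonconstant on the curve $\mc U_\tau$. Since $V=V_0=g^*W$, the geometric monodromy on this curve is trivial.

Let $Z'$ be a dense smooth affine open subset of the reduced closure of the image of $\mc U_\tau$ in $\mc M\times\tau$. The universal family over $Z'$ has finite geometric monodromy on $H^2$, because a dominant map of smooth curves has image of finite index on fundamental groups. Its generic fiber is not supersingular. After extending the finite ground field, we obtain a finite \'etale cover $Z\to Z'$ to which Lemma \ref{lemHorizontal} applies. So the family over $Z$ has zero Kodaira--Spencer map. But $Z$ is unramified over the moduli stack, so this map is injective by \ref{factKS}. This is the desired contradiction.
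\end{proof}

\section{Proof of Theorems \ref{thmMain} and \ref{thmSwept}}\label{secProof}

\begin{proof}[Proof of Theorem \ref{thmSwept}]
Let $F$ be a surface not of general type which sweeps out $X$. We may replace $F$ by any birational smooth projective model. By the classification of surfaces \cite{BM77,BM76}, we may then assume that $F$ is a K3 surface, is an abelian surface, or has a fibration over a curve whose generic fiber has arithmetic genus at most one. The last class contains the Enriques, hyperelliptic and quasi-hyperelliptic surfaces.

If $F$ has such a fibration, then the normalization of its geometric generic fiber is a curve $G$ as in Corollary \ref{corCurves}. Hence $B(X)$ holds.

Suppose that $F$ is a K3 or abelian surface. If $\Fix(F)=N(F)$, then $B(X)$ holds by Proposition \ref{propPencil}. Otherwise, Proposition \ref{propConstant} shows that $F$ is dominated by the base change of a smooth projective surface $F_0$ over $k$. Then $X$ is dominated by $C\times F_0$ for some smooth projective curve $C$. We conclude by Theorem \ref{thmKleiman}(iii) and Proposition \ref{propDescent}.
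\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
The inverses of the Lefschetz maps are Galois-equivariant. If one of them is induced by a cycle defined over a finite extension of $k$, then it is also induced by the pushforward of that cycle to $k$, divided by the degree of the extension. So we may assume that $k$ is algebraically closed.

Let $Y\to Z$ be an Iitaka fibration, where $Y$ is a smooth projective threefold birational to $X$ \cite[Chapter 10]{Iit82}. Then $\dim Z=\kappa(X)$, the field $k(Z)$ is algebraically closed in $k(Y)$, and the generic fiber $Y_\eta$ is a regular projective variety whose canonical divisor has Iitaka dimension zero. Note that $Y_\eta$ need not be smooth. Let $G$ be the normalization of the reduced geometric generic fiber, and let $\nu\colon G\to Y_\eta$ be the natural map. By \cite[Theorem 4.2]{Tan18}, there is an effective divisor $\Delta$ with
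\[
K_G+\Delta\sim\nu^*K_{Y_\eta}.
\]
As $K_{Y_\eta}$ is not big, neither is $K_G$.

If $\kappa(X)=2$, then $G$ is a curve of genus at most one, and Corollary \ref{corCurves} applies. If $\kappa(X)=1$, then a resolution of $G$ is a surface not of general type which sweeps out $X$, and Theorem \ref{thmSwept} applies.
\end{proof}

\section{Consequences of Theorems \ref{thmMain} and \ref{thmSwept}}\label{secConsequences}

Here $k$ is again an arbitrary field of characteristic $p$, and $X$ is a smooth projective geometrically connected threefold over $k$. The first statement contains Corollary \ref{corIntro}.

\begin{cor}\label{corStandard}
Suppose that $\kappa(X)\in\{1,2\}$, or that $X_{\ol k}$ is swept out by a surface not of general type.
\begin{enumerate}[(i)]
\item The standard conjectures of Lefschetz, K\"unneth and Hodge type hold for $X$.
\item For every $\ell\neq p$, numerical equivalence and $\ell$-adic homological equivalence agree for cycles on $X$ with rational coefficients.
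\item The conjectures of Lefschetz and K\"unneth type hold for every product of such threefolds, curves, surfaces and abelian varieties, and for the smooth hyperplane sections of such a product.
\item If $k$ is finitely generated, then the Tate conjecture for one-cycles on $X$ is equivalent to the Tate conjecture for divisors on $X$.
\end{enumerate}
\end{cor}

\begin{proof}
Conjecture $B(X)$ holds by Theorems \ref{thmMain} and \ref{thmSwept}, and by the descent from $\ol k$ to $k$ explained in Section \ref{secProof}. The conjecture of Hodge type for a threefold only involves cycles of codimension at most one, so it follows from the Hodge index theorem. Together with Theorem \ref{thmKleiman}(iii), this gives (i) and (iii).

For divisors, (ii) is Matsusaka's theorem. Let $z$ be a numerically trivial one-cycle. By $B(X)$, its class equals $h\cdot D$ for a $\Q$-divisor $D$. Then $D\cdot h^2=D^2\cdot h=0$. By the Hodge index theorem $D$ is numerically trivial, and hence homologically trivial. So the class of $z$ vanishes.

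Finally, cup product with $h$ and its inverse are Galois-equivariant and preserve algebraic classes. This gives (iv).
\end{proof}

\begin{cor}\label{corNegative}
If $p>5$, then the standard conjectures hold for $X$ whenever $\kappa(X)\notin\{0,3\}$.
\end{cor}

\begin{proof}
It remains to treat $\kappa(X)=-\infty$. The threefold $X_{\ol k}$ is birational to a minimal model or to a Mori fiber space \cite{BW17}. A minimal model has nonnegative Kodaira dimension \cite{XZ19}, so we are in the second case, and $X_{\ol k}$ is uniruled. It is then swept out by a ruled surface, and Corollary \ref{corStandard} applies.
\end{proof}

\begin{cor}
Suppose that $k$ is algebraically closed, and that $X$ is swept out by a K3 surface which is not the base change of a surface over $k$. Then the Picard number of $X$ equals its second Betti number.
\end{cor}

\begin{proof}
Call the K3 surface $F$. By Proposition \ref{propConstant}, we have $\Fix(F)=N(F)$. Let $Y$ be as in the proof of Proposition \ref{propPencil}. Since $H^1(F)=0$, the sequence \eqref{eqLeray} shows that $H^2(Y)=N(Y)$. By \eqref{eqBirational}, the same holds for a birational model of $Y$ which maps onto $X$. Pushing forward gives $H^2(X)=N(X)$.
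\end{proof}

\appendix
\section{Review of crystalline cohomology}\label{appCris}

We list the results on crystalline and rigid cohomology used in Sections \ref{secFixed} and \ref{secIsotrivial}. A K3 or abelian surface is called \textbf{supersingular} if all Newton slopes of its second crystalline cohomology equal one.

\begin{enumerate}[label=\textup{(A.\arabic*)},leftmargin=*]
\item\label{factMazur} Let $S$ be a K3 or abelian surface over a perfect field $L$. Then $H_L=H^2_{\mathrm{cris}}(S/W(L))$ is free, and $H_L/p=H^2_{\mathrm{dR}}(S/L)$; see \cite{Del81} for K3 surfaces. By Mazur's theorem \cite[Theorem 8.26]{BO78}, the Frobenius $\varphi$ has Hodge slopes $0,1,\dots,1,2$, and the image of $H_L\cap\varphi^{-1}(p^2H_L)$ in $H_L/p$ is $\Fil^2$. The Newton polygon lies on or above the Hodge polygon. In particular the $r$ smallest Newton slopes have sum at least $r-1$.

\item\label{factKatz} Suppose that $S$ is a K3 surface which is not supersingular. By \ref{factMazur} and duality, there is an integer $r\geq1$ such that the slopes other than one are $1\pm1/r$, each with multiplicity $r$. The break points of the Newton polygon then lie on the Hodge polygon. By the Newton--Hodge decomposition \cite[Theorem 1.6.1]{Kat79}, the part of slope $1+1/r$ is a direct summand of the crystal $H_L$, with Hodge slopes $1,\dots,1,2$. In a family of K3 or abelian surfaces, the supersingular locus is closed \cite[Theorem 2.3.1]{Kat79}.

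\item\label{factFamily} Let $f\colon\mc F\to Z$ be a smooth projective family of K3 surfaces over a smooth affine geometrically connected curve over $\F_q$. Let $\mc A$ be a $p$-adically complete flat lift of $\mc O(Z)$ to $W(\F_q)$, equipped with a lift of Frobenius. Relative crystalline cohomology in degree two gives a projective $\mc A$-module $H$ of rank $22$, with a connection $\nabla$ and a horizontal semilinear Frobenius $\varphi$. Its reduction modulo $p$ is $H^2_{\mathrm{dR}}(\mc F/Z)$ with the Gauss--Manin connection. If $L$ is an algebraic closure of $\F_q(Z)$, then there is a Frobenius-equivariant map $\mc A\to W(L)$ lifting $\mc O(Z)\subset L$, and $H\otimes_{\mc A}W(L)=H^2_{\mathrm{cris}}(\mc F_L/W(L))$ \cite[\S7]{BO78}.

\item\label{factRigid} The convergent $F$-isocrystal $H[1/p]$ comes from an overconvergent $F$-isocrystal $\mc H^\dagger$ on $Z$ \cite{MT04,Laz16}, which is self-dual up to twist. It has the same $L$-function as $R^2f_*\Q_\ell$ \cite{KM74}. Its rigid cohomology is finite-dimensional and satisfies Poincar\'e duality \cite{Ked06}. Since $Z$ is an affine curve, the trace formula \cite{ELS93} reads
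\[
L(Z,\mc H^\dagger,x)=\frac{\det(1-x\Frob\mid H^1_c(Z,\mc H^\dagger))}{\det(1-x\Frob\mid H^2_c(Z,\mc H^\dagger))}.
\]

\item\label{factKS} The map $\Fil^2\to(\Fil^1/\Fil^2)\otimes\Omega^1_Z$ induced by $\nabla$ is cup product with the Kodaira--Spencer class \cite[\S1.4]{Kat72}. For a K3 surface $S$, contraction with a nonzero two-form identifies $H^1(S,T_S)$ with $H^1(S,\Omega^1_S)$. So $\Fil^2$ is stable under $\nabla$ exactly when the Kodaira--Spencer map vanishes. Since $H^1(S,\mc O_S)=0$, the tangent space at $S$ to the moduli stack of polarized K3 surfaces is a subspace of $H^1(S,T_S)$.
\end{enumerate}

\end{document}
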